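# The Green–Griffiths–Lang conjecture for irregular surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Green–Griffiths–Lang conjecture for every smooth quasi-projective surface of log general type with nonzero first Betti number. Outside one algebraic curve, such a surface is Kobayashi hyperbolic, satisfies a second main theorem truncated at level one, and satisfies the Lang–Vojta inequality for algebraic curves. The new case is irregularity one. It includes the complement of any two transverse smooth plane curves of total degree at least four.

## 1. Introduction

Let $X$ be a smooth connected quasi-projective complex surface. Let $\bar X$ be a smooth projective compactification whose boundary $D$, possibly empty, has simple normal crossings. The surface is of *log general type* if $K_{\bar X}+D$ is big. It is *irregular* if $\bar q=h^0(\bar X,\Omega^1(\log D))$ is positive, or equivalently if $b_1(X)>0$.

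Fix a Kähler form $\theta$ on $\bar X$. For a holomorphic map $f:\{|z|>\rho\}\to\bar X$, with $\rho<1$ and image not in $D$, put
$$T_f(r)=\int_{|z|>1}\log^+\frac r{|z|}\,f^*\theta,\qquad N_1(r,f^*D)=\sum_{|z|>1,\ f(z)\in D}\log^+\frac r{|z|}.$$
For entire curves these are the usual functions, up to $O(\log r)$.

**Theorem 1.** *Let $X$ be an irregular surface of log general type. There are an algebraic curve $Z\subset\bar X$ containing $D$ and a constant $C$ with the following properties.*

**(a)** *Every nonconstant holomorphic map $\mathbb C\to X$ has image in $Z$. Every holomorphic map from the punctured disc to $X$ with image not in $Z$ extends to a map from the disc to $\bar X$.*

**(b)** *Every $f$ as above with image not in $Z$ satisfies, for $r$ outside a set of finite measure,*
$$T_f(r)\le C\,N_1(r,f^*D)+O(\log r).$$

**(c)** *The Kobayashi pseudodistance satisfies $d_X(x,x')>0$ whenever $x\notin Z$ and $x'\ne x$.*

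**(d)** *If $Y$ is a smooth projective curve and $f:Y\to\bar X$ is nonconstant with image not in $Z$, then*
$$\int_Y f^*\theta\le C\,\bigl(2g(Y)-2+\#f^{-1}(D)\bigr).$$

### Previous results

For $\bar q\ge3$, entire curves are algebraically degenerate by the theorem of Bloch and Ochiai and its logarithmic version, due to Noguchi. The truncated second main theorem of Noguchi, Winkelmann and Yamanoi [NWY] opened the case $\bar q=2$; see [NWY2, LW, W, Y]. Assertion (a) is now known for all varieties of log general type and maximal quasi-Albanese dimension [CDY1]. These arguments need a generically finite map to a semi-abelian variety, so they do not apply when $\bar q=1$.

The other general results for surfaces, those of Bogomolov and McQuillan [Bo, M] and their logarithmic versions, assume positivity of the cotangent bundle, such as $c_1^2>c_2$.

For complements of plane curves, $\bar q$ is the number of components minus one. Three components are treated in [NWY2], and in [CZ] for algebraic curves. For two components, Hou, Wang and Xie [HWX], improving on Rousseau, prove a second main theorem for *general* pairs of degrees $d_1,d_2\ge3$, or $(2,\ge5)$, or $(1,\ge8)$. Xie and Zhao [XZ] prove hyperbolicity for general pairs in the same range. The method of [GHX] concerns almost every member of a family, rather than a fixed variety.

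The paper [GHX] also reports an announcement by Alpöge of the Vojta and Bombieri–Lang conjectures, without public proofs. That announcement bears on the statements below about algebraic curves. We do not use it.

### What is new

Theorem 1 settles the case $\bar q=1$, with no genericity assumption and no condition on Chern numbers. It has the following consequences.

**Corollary 2.**

1. *An irregular projective surface of general type contains only finitely many rational and elliptic curves, and they contain every nonconstant entire curve. It is Kobayashi hyperbolic if and only if it has no such curves.*
2. *Assertions (a)–(d) hold for $\mathbb P^2\setminus D$ whenever $D$ is a reducible nodal curve of degree at least $4$. If $D$ is the union of two very general curves of total degree at least $5$, then $\mathbb P^2\setminus D$ is hyperbolically embedded in $\mathbb P^2$.*
3. *If a surface $X$ of log general type contains a Zariski dense entire curve, then every representation $\pi_1(X)\to\mathrm{GL}_N(\mathbb C)$ has finite image.*

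Our constant $C$ is not effective, and we do not obtain the sharp constant predicted by Griffiths and Vojta. We do not treat surfaces without an irregular finite étale cover.

### Method

Suppose that $X$ fibres over an elliptic curve or over $\mathbb C^*$. We pull the fibration back to the universal cover $\mathbb C$ and prove that it has only finitely many holomorphic sections (§3). The main point is that two sections which stay close over a half-plane are equal. Their distance, measured by a suitable pluricanonical form, would vanish on a lattice and grow too slowly to do so. We then show that a counterexample to Theorem 1 would follow these finitely many sections on almost all of its area, which contradicts bigness (§4).

Several ideas are borrowed. Normality of sections of stable families goes back to Noguchi [N]. The growth argument is in the spirit of Carlson's theorem. The passage from half-planes to finiteness comes from expansive dynamics [BL]. The comparison of Poincaré areas through limit currents is inspired by McQuillan's work on Vojta's $1+\varepsilon$ conjecture; see [Ga].

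We write $\mathbb D$ for the unit disc and normalize $dd^c\log|z|^2=\delta_0$. The letter $C$ in an estimate denotes a constant that may change.

## 2. Fibrations and local models

In §§2–4 we assume that $X$ dominates a smooth curve of nonpositive Euler characteristic. The remaining case is treated in §5.

It suffices to prove Theorem 1 after blowing up $\bar X$ and replacing $D$ by its reduced preimage. This preserves log general type. After blowing up and taking a Stein factorization, we have a morphism $\pi:\bar X\to\bar B$ with connected fibres and a Zariski open set $B\subset\bar B$ such that
$$\pi(X)\subset B,\qquad \chi(B)\le0.$$
Choose a nonempty finite set $\Sigma\subset B$ such that over $U=B\setminus\Sigma$ the map $\pi$ is smooth and $D$ is finite étale. The curve $U$ is hyperbolic. The fibres of $X$ over $U$ are also hyperbolic, because $K_{\bar X}+D$ is big.

Let $b\in\bar B$, with local coordinate $t$. After a base change $t=c\tau^e$, stable reduction gives a family $\mathcal Y^{st}$ of stable pointed curves over a neighbourhood of the closure of $\Delta=\{|\tau|<1\}$. Let $\Gamma$ be the union of its marked sections, and let $\mathcal Y$ be its minimal resolution. Over $\tau\ne0$ the pair $(\mathcal Y,\Gamma)$ is the pullback of $(\bar X,D)$. We call this the *local model* at $b$. For $b\in U$ we take $e=1$. Since $\mathcal Y$ is smooth, each of its sections meets the central fibre at a smooth point of that fibre.

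**Lemma 3.**

1. *The holomorphic maps $\varphi:\mathbb D\to\mathcal Y^{st}|_\Delta$ for which $\varphi(\mathbb D\setminus\{0\})$ misses $\Gamma$ and the central fibre are locally equicontinuous.*
2. *The sections of $\mathcal Y$ over $\Delta$ that miss $\Gamma$ for $\tau\neq0$, together with the components of $\Gamma$, form a compact set for locally uniform convergence.*

*Proof.* (1) Otherwise Brody–Zalcman rescaling produces a nonconstant entire curve $g$. By Liouville's theorem it lies in a fibre.

Near a marked point, $\Gamma$ has an equation $y=0$. Near a node, the family has an equation $x_1x_2=\tau^k$. Along each rescaled map, these functions $y,x_1,x_2$ can vanish only at the point corresponding to $0\in\mathbb D$. We may assume that these points converge to some $z_0\in\mathbb P^1$.

If $g$ took a marked or nodal value at a point other than $z_0$, Hurwitz's theorem would make $g$ constant. So $g$ maps $\mathbb C\setminus\{z_0\}$ into the smooth unmarked part of a component. That curve is hyperbolic by stability, a contradiction.

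(2) By (1) and Hurwitz's theorem the assertion holds in $\mathcal Y^{st}$. Suppose that $\sigma_n\to\sigma$ there, and that $\sigma$ passes through a singular point $x_1x_2=\tau^k$. Then $x_1\circ\sigma$ vanishes to some order $l$ with $0<l<k$. For large $n$, the function $x_1\circ\sigma_n$ has $l$ zeros near $0$, and they all lie at $0$. Hence $(x_1\circ\sigma_n)/\tau^l$ converges to a unit. Since $(\tau,x_1/\tau^l)$ are coordinates on $\mathcal Y$ near the lift of $\sigma(0)$, we have convergence in $\mathcal Y$. ∎

## 3. Finiteness of entire sections

In this section $\chi(B)=0$. Write the universal cover as $p:\mathbb C\to B=\mathbb C/\Lambda$. Either $\Lambda$ is a lattice, or $\Lambda=2\pi i\mathbb Z$ and $p(z)=e^z$. In the local models we use the coordinate $z$ at points of $B$, and $e^{\pm z}$ at the two ends of $\mathbb C^*$.

Fix $b_0\in U$. By Kodaira's lemma there are $m\ge1$ and
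$$0\ne\Omega\in H^0\bigl(\bar X,\ m(K_{\bar X}+D)-D-\pi^*b_0\bigr).$$
Thus $\Omega$ is holomorphic on $X$, has poles of order at most $m-1$ along $D$, and vanishes on the fibre over $b_0$. Let
$$\omega=\Omega/(dz)^m$$
be the associated $m$-differential along the fibres.

**Lemma 4.** *Suppose $B=\mathbb C^*$. If $|\operatorname{Re}z|$ is large, every holomorphic disc $\varphi:\mathbb D\to X$ in the fibre over $e^z$ satisfies $|\varphi^*\omega|(0)\le C|\operatorname{Re}z|^m$.*

*Proof.* Use the local model at the relevant end. Logarithmic pluricanonical forms pull back to logarithmic pluricanonical forms, and $dz$ is a constant multiple of $d\tau/\tau$. Hence $\omega$ has no pole along the reduced central fibre. As $\mathcal Y^{st}$ is normal, $\omega$ is locally a bounded function times
$$(dy)^m,\qquad y\,(dy/y)^m,\qquad\text{or}\qquad(dx_1/x_1)^m$$
at an ordinary point, a marked point, or a node respectively.

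By Lemma 3(1), $\varphi$ maps a disc of fixed radius into one of finitely many such charts. A zero-free holomorphic function $x$ with $|x|<1$ on that disc satisfies $|x'/x|(0)\le C\log(1/|x(0)|)$. At a marked point, $|y|\,|\log|y||^m$ is bounded. At a node, $|x_1|\ge|\tau|^k$. The estimate follows. ∎

### 3.1. A compact space of sections

Consider the local model at a point of $\Sigma$, and let $\sigma$ be a section of $\mathcal Y$. For $k\ge1$, let $[\sigma]_k$ be the set of sections congruent to $\sigma$ modulo $\tau^k$. Let $[\sigma]_0$ be the set of sections meeting the same component of the central fibre as $\sigma$. These *classes* are closed, and any two are nested or disjoint.

Blow up the point of the section over $\tau=0$ successively $k$ times. The section then meets a component of the central fibre that depends only on $[\sigma]_k$. Call the class *admissible* if $\omega$ has no pole along this component.

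**Lemma 5.** *There are finitely many disjoint admissible classes that contain every section of $\mathcal Y$ induced by a local holomorphic section of $X\to B$.*

*Proof.* Resolve $\mathcal Y\dashrightarrow\bar X$ by point blow-ups $\mathcal Y'\to\mathcal Y$ over $\tau=0$. An induced section $\sigma$ meets the central fibre of $\mathcal Y'$ at a smooth point $P$. The component through $P$ is the one associated with $[\sigma]_k$, where $k$ counts the blow-ups centred on the section. This component determines the class, so only finitely many classes occur.

The image of $P$ lies in $X$, and $\pi$ is a submersion there because a section passes through it. So $\omega$ is a holomorphic relative differential there, and its pullback is holomorphic at $P$. Thus the class is admissible. Keep only the maximal classes. ∎

Fix such classes for each point of $\Sigma$. Let $\mathcal S$ be the set of holomorphic maps $\sigma:p^{-1}(U)\to\bar X$ with $\pi\circ\sigma=p$ such that:

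- the image of $\sigma$ lies either in $X$ or in $D$;
- at each point of $p^{-1}(\Sigma)$, the induced section of the local model extends over $\tau=0$ and belongs to one of the chosen classes.

By Lemma 3(2), Hurwitz's theorem and a diagonal argument, $\mathcal S$ is compact for locally uniform convergence. Convergence in $\mathcal S$ implies convergence in the local model at each point of $\mathbb C$. In particular, the class of $\sigma$ at a given point of $p^{-1}(\Sigma)$ is a locally constant function of $\sigma$.

Fix a metric $\varrho$ on $\mathcal S$ inducing this topology. The group $\Lambda$ acts by $(\lambda\sigma)(z)=\sigma(z+\lambda)$. Let $\mathcal S_D$ consist of the sections lying in $D$, and put $\mathcal S^\circ=\mathcal S\setminus\mathcal S_D$.

### 3.2. Rigidity on a half-plane

We consider two cases:

- **Case I:** $\mathcal A=\mathcal S$ and $\mathcal B=\mathcal S_D$.
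- **Case II:** $\mathcal S^\circ$ is compact, and $\mathcal A=\mathcal B=\mathcal S^\circ$.

**Proposition 6.** *In either case there is $\varepsilon>0$ with the following property. Let $\sigma_1\in\mathcal A$ and $\sigma_2\in\mathcal B$, and let $v\ne0$ lie in the real span of $\Lambda$. If*
$$\varrho(\lambda\sigma_1,\lambda\sigma_2)\le\varepsilon\quad\text{for all }\lambda\in\Lambda\text{ with }\langle\lambda,v\rangle<0,$$
*then $\sigma_1=\sigma_2$.*

*Proof.* Suppose $\sigma_1\ne\sigma_2$. In this proof $o(1)$ denotes a quantity tending to $0$ with $\varepsilon$, uniformly in the sections and in $z$.

The sections lying in $D\cup\operatorname{Supp}\operatorname{div}\Omega$ form a finite $\Lambda$-invariant set. For small $\varepsilon$ it cannot contain both $\sigma_1$ and $\sigma_2$. So we may assume that it does not contain $\sigma_1$, after exchanging the two sections in Case II if necessary.

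In Case II, compactness has a further consequence. Over any compact subset of $U$, the sections in $\mathcal S^\circ$ stay a fixed distance from $D$.

**Step 1: a periodic cover, independent of $\varepsilon$.**

If $B=\mathbb C^*$, choose $a_0>1$ so that $p^{-1}(\Sigma\cup\{b_0\})$ lies in $|\operatorname{Re}z|<a_0$ and Lemma 4 applies outside this strip. Put $a=a_0+150m$.

In the local model at $b\in B$, call a coordinate chart $(\tau,y)$ with $|y|<1$ a *box* if it misses $\Gamma$ or meets it exactly in $\{y=0\}$. By compactness there are finitely many boxes and a closed disc about $\tau=0$ over which each section of $\mathcal S$ lies in the part $|y|<1/3$ of some box. The interior of this disc projects to a disc about $b$.

Choose finitely many such discs covering $B$, or covering the image of $|\operatorname{Re}z|\le a+1$ if $B=\mathbb C^*$. Take them small, so that a point of $\Sigma$ lies only in the closure of its own disc. Their lifts to $\mathbb C$ form a periodic family of discs $V$. If $B=\mathbb C^*$, add the half-planes $V_\pm=\{\pm\operatorname{Re}z>a\}$.

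Fix a periodic partition of unity $(\chi_V)$ subordinate to this cover. If $B=\mathbb C^*$, take the functions belonging to discs to be supported in $|\operatorname{Re}z|<a+1$.

By hypothesis there is a half-plane $H$ with the following property. Over each disc $V$ meeting $H$, the two sections lie in a common box, their coordinates $y_i=y\circ\sigma_i$ satisfy $|y_2-y_1|=o(1)$, and they have the same class if $V$ is centred over $\Sigma$. In Case I we have $y_2=0$. If $B=\mathbb C^*$, the boundary of $H$ is horizontal. We shrink $H$ by bounded amounts without comment.

**Step 2: functions on the discs.**

Write $\omega=G(\tau,y)(dy)^m$ in the box, and put
$$F_V(\tau)=(y_2-y_1)^m\,G(\tau,y_1).$$
This function is holomorphic for $\tau\ne0$ and is not identically zero. We claim that it is holomorphic at $0$. This is clear unless $V$ is centred over $\Sigma$. In that case let $[\sigma_1]_k$ be the common class.

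If the box meets $\Gamma$, put $j=m-1$ and $\nu=\operatorname{ord}_0y_1$. Otherwise put $j=\nu=0$. Then $G=y^{-j}G_1$, where $G_1$ has poles only along $\tau=0$. In the coordinate $\xi=(y-y_1)/\tau^k$ we have
$$\omega=\tau^{km}(y_1+\tau^k\xi)^{-j}\,G_1(\tau,y_1+\tau^k\xi)\,(d\xi)^m.$$
Admissibility therefore says that $\tau^{km-j\min(k,\nu)}G_1(\tau,y_1+\tau^k\xi)$ is holomorphic near $(0,0)$. Setting $\xi=0$ gives
$$\operatorname{ord}_0G(\tau,y_1)\ge-km-j\max(\nu-k,0)\ge-m\max(k,\nu).\tag{1}$$

On the other hand, $\operatorname{ord}_0(y_2-y_1)\ge k$, because the classes agree. We also have $\operatorname{ord}_0(y_2-y_1)\ge\nu$. This is clear in Case I, and when the box misses $\Gamma$. In the remaining case, $|y_2-y_1|<|y_1|$ on the boundary circle, and neither $y_i$ vanishes for $\tau\ne0$. Rouché's theorem then gives $\operatorname{ord}_0y_2=\nu$. Together with (1), this proves the claim.

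The functions $F_V$ are uniformly bounded on the boundary circles. In Case I this holds because $j<m$, and in Case II because $\sigma_1$ stays away from $D$. Hence the subharmonic functions
$$u_V(z)=\frac1e\sum_{\tau\mapsto z}\log|F_V(\tau)|$$
are uniformly bounded above. Moreover $F_V$ vanishes at every point over $b_0$, by the choice of $\Omega$.

The overlaps of distinct discs lie over a compact subset of $U$. On an overlap, let $y$ and $y'$ be fibre coordinates coming from the two boxes, for any choices of $\tau$. By Taylor's formula,
$$\frac{F_{V'}}{F_V}=\left(\frac{y_2'-y_1'}{(y_2-y_1)\,\frac{dy'}{dy}(y_1)}\right)^m=1+o(1).$$
Thus $u_V-u_{V'}$ is harmonic and $o(1)$ on the overlap.

**Step 3: the two ends, when $B=\mathbb C^*$.**

We treat $V_+$; the other end is symmetric. Put $H_+=\{\operatorname{Re}z>a_0\}$.

We use Bers's simultaneous uniformization [Be]. Since $H_+$ is simply connected, the universal cover of the pullback of $X$ to $H_+$ is isomorphic over $H_+$ to
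$$\{(z,\zeta):\zeta\in\mathcal D_z\},$$
where each $\mathcal D_z\subset\mathbb C$ is a bounded Jordan domain. The complement of this set in $H_+\times\mathbb C$ is a disjoint union of graphs of holomorphic functions $\beta:H_+\to\mathbb C$.

For $z$ in the half-strip $L=H\cap\{a\le\operatorname{Re}z\le a+1\}$, define a path in the fibre of $X$, starting at $\sigma_1(z)$:

- In Case II, take the short segment to $\sigma_2(z)$.
- In Case I, take the positively oriented loop $|y|=|y_1|$ around the nearby puncture.

Its homotopy class does not depend on the box and varies continuously with $z$. So there are holomorphic functions $\zeta_1,\zeta_2$ on all of $H_+$ which, over $L$, are the endpoints of a lift of this path. They lift $\sigma_1,\sigma_2$ in Case II, and they are two lifts of $\sigma_1$ in Case I.

Write $\omega=G_+(z,\zeta)(d\zeta)^m$ and put
$$F_+=(\zeta_2-\zeta_1)^m\,G_+(z,\zeta_1).$$
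Let $u_{V_+}=\log|F_+|$ in Case II, and $u_{V_+}=\log|F_+|-m\log2\pi$ in Case I.

To compare this with Step 2, fix $z\in L$. Use the coordinate $s=y$ in Case II, and $s=(2\pi i)^{-1}\log y$ in Case I. Let $s_1,s_2$ be its values at the ends of the path. The map $s\mapsto\zeta$ is univalent on a disc about $s_1$ whose radius $R$ satisfies $|s_2-s_1|/R=o(1)$. In Case I, univalence holds because a loop around a puncture of a hyperbolic curve has infinite order. Koebe's distortion and one-quarter theorems now give, over $L$,
$$u_{V_+}-u_V=o(1),\qquad|\zeta_2-\zeta_1|\le\delta(z):=\operatorname{dist}(\zeta_1(z),\partial\mathcal D_z).\tag{2}$$
The difference $u_{V_+}-u_V$ is harmonic, being the logarithm of the modulus of a meromorphic function without zeros or poles.

Next let $z\in H$ with $x=\operatorname{Re}z\ge a$, and put $z'=a+i\operatorname{Im}z$. Choose a graph $\beta$ with $|\zeta_1-\beta|=\delta$ at $z$. The complement of $\mathcal D_{z'}$ is connected and unbounded. So there is another graph $\beta'$ with $|\beta'-\beta|=|\zeta_1-\beta|$ at $z'$. The holomorphic functions
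$$g_i=\frac{\zeta_i-\beta}{\beta'-\beta}$$
omit $0$ and $1$ on $H_+$. By (2), $|g_1(z')|=1$ and $|g_2(z')|\le2$.

Ahlfors's form of Schottky's theorem [A] states that a holomorphic $g:\mathbb D\to\mathbb C\setminus\{0,1\}$ satisfies
$$\log|g(w)|\le\frac{1+|w|}{1-|w|}\bigl(7+\log^+|g(0)|\bigr).$$
Apply it to $g_2$ and $1/g_1$ on $H_+$, with base point $z'$. At $z$ we obtain
$$\frac{|\zeta_2-\zeta_1|}{\delta}=\left|\frac{g_2}{g_1}-1\right|\le1+\exp\left(15\,\frac{x-a_0}{a-a_0}\right).$$
Lemma 4, applied to the disc of radius $\delta$ about $\zeta_1$, gives $\delta^m|G_+(z,\zeta_1)|\le Cx^m$. Since $a-a_0=150m$, it follows that
$$u_{V_+}(z)\le C+x/8.\tag{3}$$

**Step 4: gluing.**

Put $u=\sum_V\chi_Vu_V$ on $H$. This function is finite off a discrete set. Near a point of the support of $\chi_V$ we have
$$u=u_V+\sum_{V'}\chi_{V'}(u_{V'}-u_V).$$
By interior estimates for harmonic functions, the last sum is $o(1)$ in the $C^2$ norm.

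*Suppose that $B$ is elliptic.* Let $\psi$ be the periodic Green function, with
$$\Delta\psi=2\pi\sum_{p(z)=b_0}\delta_z-c,\qquad c>0.$$
Put $w=u-\psi$. Since the $F_V$ vanish over $b_0$, we have $\Delta w\ge c/2$ for small $\varepsilon$. The function $w$ is bounded above away from small discs about $p^{-1}(b_0)$, and hence everywhere by the maximum principle. On any disc $|z-z_0|<R$ in $H$, the maximum principle then gives
$$w(z)\le C-\frac c8\bigl(R^2-|z-z_0|^2\bigr).$$
Fix $z$ and let $R\to\infty$, keeping $R-|z-z_0|$ equal to a small positive constant. We get $w\equiv-\infty$, a contradiction.

*Suppose that $B=\mathbb C^*$.* Choose $z_0$ with $e^{z_0}=b_0$ and put $\psi=\log|\sinh((z-z_0)/2)|$. Away from small discs about $p^{-1}(b_0)$ we have $\psi=|\operatorname{Re}z|/2+O(1)$.

The gluing error is supported in the fixed strip $|\operatorname{Re}z|\le a+1$. So there is a convex function $\phi$, with $0\le\phi(x)\le o(1)|x|$, for which
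$$w=u-\psi+\phi(\operatorname{Re}z)$$
is subharmonic on $H$. For small $\varepsilon$, estimate (3) and the maximum principle give
$$w\le C-|\operatorname{Re}z|/4.$$
A subharmonic function bounded above on a closed half-plane is at most the Poisson integral of its boundary values. Here the boundary is horizontal, so that integral is $-\infty$. This is again a contradiction. ∎

### 3.3. Finiteness

**Theorem 7.** *The set $\mathcal S$ is finite, and each of its elements has image in an algebraic curve.*

*Proof.* We first show that in either case of Proposition 6, the distances between distinct elements $\sigma\in\mathcal A$ and $\sigma'\in\mathcal B$ are bounded below.

Suppose instead that $\sigma_n\ne\sigma_n'$ and $\varrho(\sigma_n,\sigma_n')\to0$. By Proposition 6 there is $\lambda_n\in\Lambda$ with
$$\varrho(\lambda_n\sigma_n,\lambda_n\sigma_n')>\varepsilon.$$
Choose it of least absolute value. Then $|\lambda_n|\to\infty$. After passing to a subsequence, $\lambda_n/|\lambda_n|\to v$, and the translated pairs converge to a pair $(\sigma,\sigma')\in\mathcal A\times\mathcal B$ with $\varrho(\sigma,\sigma')\ge\varepsilon$.

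If $\langle\lambda,v\rangle<0$, then $|\lambda_n+\lambda|<|\lambda_n|$ for large $n$. By minimality, $\varrho(\lambda\sigma,\lambda\sigma')\le\varepsilon$. This contradicts Proposition 6.

Case I now shows that the points of $\mathcal S_D$ are isolated in $\mathcal S$. Therefore $\mathcal S^\circ$ is compact, and Case II shows that it is finite. The set $\mathcal S_D$ is finite as well.

Each $\sigma\in\mathcal S$ is thus periodic under a subgroup of finite index in $\Lambda$. It extends over $p^{-1}(\Sigma)$ as a map to $\bar X$. If $B$ is elliptic, its image is algebraic by Chow's theorem.

If $B=\mathbb C^*$, then near each end $\sigma$ induces a map from a punctured disc to $\mathcal Y^{st}$ missing $\Gamma$ and the central fibre. By Lemma 3(1), this map is Lipschitz for the Poincaré metric. It has finite area near the puncture, so it extends. Chow's theorem applies again. ∎

Let $Z_0$ be the union of $D$, the fibres over $\bar B\setminus U$, and the curves given by Theorem 7.

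**Corollary 8.** *For every compact set $M\subset\bar X\setminus Z_0$ there is $R>0$ such that no holomorphic map $\sigma:\{|z-z_0|<R\}\to X$ with $\pi\circ\sigma=p$ has $\sigma(z_0)\in M$.*

*Proof.* Otherwise take such maps with $R\to\infty$, and translate by $\Lambda$ to keep the centres bounded. By Lemmas 3 and 5, a subsequence converges to an element of $\mathcal S$ whose image meets $M$. This is impossible. ∎

## 4. From sections to arbitrary curves

We return to the assumption $\chi(B)\le0$. If $\chi(B)<0$, let $Z_0$ be the union of $D$ and the fibres over $\bar B\setminus U$.

Choose a nonempty Zariski open set $U'\subset U$ over which $Z_0$ is étale. Add the fibres over $\bar B\setminus U'$ to $Z_0$, and blow up points of these fibres until the total transform has simple normal crossings. We keep the notation $\bar X,D,\theta$ on the new surface. Corollary 8 remains valid there.

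Add four general very ample curves. We obtain a simple normal crossing curve $Z_1=\sum C_j$ containing $Z_0$, for which every
$$C_j^\circ=C_j\setminus\bigcup_{i\ne j}C_i$$
is hyperbolic. The complement of $Z_1$ has no nonconstant entire curve, since it maps to $U'$ with hyperbolic fibres.

Green's theorem [Gr] states that if no stratum of such a pair contains a nonconstant entire curve, then the complement is hyperbolically embedded. Thus
$$\operatorname{Hol}(\mathbb D,\bar X\setminus Z_1)\text{ is relatively compact in }\operatorname{Hol}(\mathbb D,\bar X).\tag{4}$$

Finally write $K_{\bar X}+D\equiv A+E$, with $A$ an ample and $E$ an effective $\mathbb Q$-divisor. We prove Theorem 1 with
$$Z=Z_1\cup\operatorname{Supp}E.$$

### 4.1. Test sequences

An *orbifold structure* $S$ on a Riemann surface $Y$ assigns orders $\nu_y\in\{1,2,\infty\}$, equal to $1$ off a discrete set. Points of order $\infty$ are deleted. If $S$ is hyperbolic, let $\kappa_S$ be its Poincaré area form, of curvature $-1$, divided by $2\pi$.

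When $\chi(B)=0$, fix $b_1\in\Sigma$ and let $B_2$ be $B$ with order $2$ at $b_1$. This orbifold is hyperbolic, and $\int\kappa_{B_2}=1/2$.

Let $f:Y\to\bar X$ be nonconstant with image not in $Z$, and put $h=\pi\circ f$. We use three orbifold structures on $Y$.

- $S_1$: delete $f^{-1}(D)$ and $h^{-1}(\bar B\setminus U')$.
- $S_2$: delete $f^{-1}(D)$ and the multiple points of $h^*b_1$, and give order $2$ to the remaining points of $h^{-1}(b_1)$. This is used only when $\chi(B)=0$ and $h$ is nonconstant.
- $S_3$: delete $f^{-1}(Z_1)$.

All three are hyperbolic. Indeed, $S_1$ and $S_3$ map nonconstantly to a variety without entire curves, and $h:S_2\to B_2$ is a nonconstant orbifold map.

Now take a sequence of such maps $f_n:Y_n\to\bar X$, with compactly supported weights $w_n\ge0$ on $Y_n$. For a form or divisor $\alpha$ on $Y_n$, write $\langle\alpha\rangle=\int w_n\alpha$. Discrete sets are regarded as reduced divisors. Put $T_n=\langle f_n^*\theta\rangle$. We usually omit the index $n$ from the maps.

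We call this a *test sequence* if $T_n\to\infty$ and the following hold.

- **(T1)** $\langle f^*dd^c\phi\rangle=o(T_n)$ for every smooth function $\phi$ on $\bar X$.
- **(T2)** $\langle f^*C'\rangle\le\langle f^*c_1(C')\rangle+o(T_n)$ for every component $C'$ of $Z$, where $c_1(C')$ is a fixed smooth Chern form.
- **(T3)** $\langle\kappa_S\rangle\le\sum_y(1-1/\nu_y)w_n(y)+o(T_n)$ for each of $S=S_1,S_2,S_3$ that is in use.
- **(T4)** $\langle f^{-1}(D)\rangle=o(T_n)$.

**Proposition 9.** *There is no test sequence.*

*Proof.* Pass to a subsequence along which $\alpha\mapsto\langle f^*\alpha\rangle/T_n$ converges to a positive current $T$. Then $T(\theta)=1$, and $dd^cT=0$ by (T1). So $T$ has well-defined intersection numbers with divisor classes. By (T2), $T\cdot E\ge0$. Hence
$$T\cdot(K_{\bar X}+D)>0.\tag{5}$$

The distribution $\pi_*T$ is harmonic on $\bar B$, so it is a constant $d\ge0$. By (T2),
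$$\langle h^*b\rangle\le(d+o(1))T_n\qquad(b\in\bar B\setminus U').\tag{6}$$
If $\kappa$ is a nonnegative integrable form on $\bar B$, smooth off a finite set, then approximation from below gives
$$\langle h^*\kappa\rangle\ge\Bigl(d\int\kappa-o(1)\Bigr)T_n.\tag{7}$$

**Step 1: $T$ is supported on $Z_1$.**

Put $k=\#(B\setminus U')$. By (7), the Schwarz lemma, (T3), (T4) and (6),
$$\bigl(d(k-\chi(B))-o(1)\bigr)T_n\le\langle h^*\kappa_{U'}\rangle\le\langle\kappa_{S_1}\rangle\le(dk+o(1))T_n.$$
Thus $d\chi(B)=0$, and the nonnegative form $\kappa_{S_1}-h^*\kappa_{U'}$ satisfies
$$\langle\kappa_{S_1}-h^*\kappa_{U'}\rangle=o(T_n).\tag{8}$$

Let $M\subset\bar X\setminus Z_1$ be compact. Consider a holomorphic disc in $X|_{U'}$ centred at a point of $M$. By the Schwarz lemma in $U'$, a smaller disc of fixed radius lies over the punctured base of one of finitely many local models at points of $U'$. By Lemma 3(1), its derivative at the centre is bounded. Applying this to the universal cover of $S_1$ gives
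$$f^*\theta\le C\kappa_{S_1}\quad\text{on }f^{-1}(M).\tag{9}$$
If $d=0$, then $\langle\kappa_{S_1}\rangle=o(T_n)$, and Step 1 follows.

Suppose that $d>0$. Then $\chi(B)=0$, and $h$ is nonconstant for large $n$. Each point of $h^{-1}(b_1)\setminus f^{-1}(D)$ has $1-1/\nu_y$ at most half its multiplicity. The argument for (8) therefore also gives
$$\kappa_{S_2}-h^*\kappa_{B_2}\ge0,\qquad\langle\kappa_{S_2}-h^*\kappa_{B_2}\rangle=o(T_n).\tag{10}$$

We claim that there is $\eta>0$, depending only on $M$, such that
$$h^*\kappa_{B_2}\le(1-\eta)\kappa_{S_2}\quad\text{on }f^{-1}(M).\tag{11}$$

Let $f(y)\in M$. Take orbifold universal covers $Q:\mathbb D\to S_2$ and $P:\mathbb D\to B_2$ with $Q(0)=y$ and $P(0)=h(y)$. Lift $h$ to a map $\tilde h:\mathbb D\to\mathbb D$ fixing $0$. Write $P=p\circ\tilde P$, where $\tilde P:\mathbb D\to\mathbb C$ is a branched covering, and put $z_0=\tilde P(0)$. Let $R$ be as in Corollary 8.

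Segments of length $R$ starting at $z_0$ have uniformly bounded length in the metric pulled back from $B_2$, because its singularities have the form $|t|^{-1/2}|dt|$. So they lift under $\tilde P$ to paths from $0$ inside a disc $\mathbb D_\rho$, with $\rho<1$ depending only on $M$.

If $|\tilde h'(0)|$ is close enough to $1$, then $\tilde h$ is close to a rotation on compact sets and has an inverse branch on $\mathbb D_\rho$. The map $\Phi=Q\circ\tilde h^{-1}$ takes values in $Y\setminus f^{-1}(D)$ and satisfies $h\circ\Phi=P$. The map $h$ is unramified on the image of $\Phi$. Over $b_1$ this holds by the definition of $S_2$, and elsewhere it holds because $P$ is unramified.

Consequently the local solution $s$ of $h\circ s=p$ with $s(z_0)=y$ continues along every radius of $\{|z-z_0|<R\}$. It defines a holomorphic map from that disc to $Y\setminus f^{-1}(D)$. Then $f\circ s$ contradicts Corollary 8. This proves (11).

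On $\pi(M)$ the forms $\kappa_{U'}$ and $\kappa_{B_2}$ are comparable. By (9) and (11),
$$f^*\theta\le C(\kappa_{S_1}-h^*\kappa_{U'})+C(\kappa_{S_2}-h^*\kappa_{B_2})\quad\text{on }f^{-1}(M).$$
Now (8) and (10) complete Step 1.

**Step 2: $T=\sum n_j[C_j]$ with constants $n_j\ge0$.**

Near a smooth point, write $Z_1=\{y=0\}$. For a cutoff function $\chi$, the support condition gives
$$0=T\bigl(dd^c(\chi|y|^2)\bigr)=T(\chi\,dd^c|y|^2).$$
By positivity and the Cauchy–Schwarz inequality, $T$ is therefore a nonnegative distribution times $[Z_1]$ near this point. That distribution is harmonic, because $dd^cT=0$. A nonnegative harmonic function on a compact Riemann surface minus a finite set is constant.

The remainder $T-\sum n_j[C_j]$ is positive, $dd^c$-closed and supported at the nodes. Testing it on $dd^c\phi$, with $\phi$ strictly plurisubharmonic near the nodes, shows that it is zero.

**Step 3: a lower bound for $\langle\kappa_{S_3}\rangle$.**

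Let $\beta$ be a smooth real $(1,1)$-form on $\bar X$ whose restriction to each $C_j^\circ$ is at most $\kappa_{C_j^\circ}$. Let $\epsilon>0$. There is a neighbourhood $W$ of $Z_1$ such that every holomorphic disc $\varphi:\mathbb D\to\bar X\setminus Z_1$ with $\varphi(0)\in W$ satisfies
$$\varphi^*\beta\le(1+\epsilon)\kappa_{\mathbb D}\quad\text{at }0.$$
Indeed, by (4), a sequence of counterexamples would have a limit centred on $Z_1$. By Hurwitz's theorem, that limit is a node or lies in some $C_j^\circ$. This contradicts the Schwarz lemma.

Hence $f^*\beta\le(1+\epsilon)\kappa_{S_3}$ on $f^{-1}(W)$. By Step 1, the complement contributes $o(T_n)$ to $\langle f^*\beta\rangle$. Let $\epsilon\to0$, and let the restrictions of $\beta$ increase to the forms $\kappa_{C_j^\circ}$. Gauss–Bonnet and adjunction give
$$\liminf\frac{\langle\kappa_{S_3}\rangle}{T_n}\ge-\sum_jn_j\,\chi(C_j^\circ)=T\cdot(K_{\bar X}+Z_1).$$

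On the other hand, (T2), (T3) and (T4) give
$$\limsup\frac{\langle\kappa_{S_3}\rangle}{T_n}\le T\cdot(Z_1-D).$$
So $T\cdot(K_{\bar X}+D)\le0$, contradicting (5). ∎

### 4.2. Proof of Theorem 1 for fibred surfaces

We first record the integrated form of Gauss–Bonnet. Use the weight $\log^+(r/|z|)$, either on $Y=\mathbb D$ with $1/2<r<1$, or on $Y=\{|z|>\rho\}$ with the weight set to zero for $|z|\le1$.

Write $\kappa_S=\mu^2\,dx\,dy/2\pi$ and $I(r)=\langle\kappa_S\rangle$. We have
$$\Delta\log\mu=\mu^2-2\pi\sum_y(1-1/\nu_y)\delta_y.$$
Jensen's formula gives
$$I(r)\le\sum_y(1-1/\nu_y)w(y)+\frac1{2\pi}\int_0^{2\pi}\log\mu(re^{it})\,dt+e(r).$$
On the exterior domain, $e(r)=O(\log r)$ with a constant depending on $S$. On the disc, if $0$ has order one, we may take $e(r)=0$, since $\mu(0)\ge2$ by the Schwarz lemma.

The mean of $\mu^2$ on the circle of radius $r$ is $(rI')'/r$. An increasing absolutely continuous function $J\ge0$ satisfies $J'\le100(1+J)^2$ outside a set of measure at most $1/100$. Apply this to $I$ and to $rI'$, and use the concavity of the logarithm. Outside a set of radii of measure at most $1/50$ we obtain
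$$I(r)\le\sum_y(1-1/\nu_y)w(y)+C\log(2+r+I(r))+e(r),\tag{12}$$
where $C$ is an absolute constant.

*Proof of (b).* Suppose that no constant works. For each $n$ there is then a map $f_n$ of infinite area on $|z|>1$, with image not in $Z$, such that
$$T_{f_n}(r)>nN_1(r,f_n^*D)$$
on a set of infinite measure. Infinite area means that $\log r=o(T_{f_n}(r))$.

For fixed $n$, Jensen's formula gives (T1) with error $O(\|\phi\|_{C^2}\log r)$ and (T2) with error $O(\log r)$. Choose $r_n$ in the set above and outside the exceptional sets of (12). Take it so large that all these errors are at most $T_n/n$, or $\|\phi\|_{C^2}T_n/n$ in (T1). This gives a test sequence, contradicting Proposition 9.

*Proof of (a).* By (b), a map from a punctured neighbourhood of infinity to $X$ with image not in $Z$ has finite area near infinity. So it extends. If $f:\mathbb C\to X$ is nonconstant, then $f\circ\exp$ is periodic and has infinite area. Its image must therefore lie in $Z$.

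*Proof of (d).* By (a), the integer $2g(Y)-2+\#f^{-1}(D)$ is positive. If no constant works, there is a sequence of maps for which it is $o(T_n)$, where we take $w_n=1$. Stokes's theorem gives (T1) and (T2), and Gauss–Bonnet gives (T3). Condition (T4) is immediate. This contradicts Proposition 9.

*Proof of (c).* By Royden's infinitesimal description of $d_X$, it suffices to exclude maps $f_n:\mathbb D\to X$ with $f_n(0)\to x\notin Z$ and $|f_n'(0)|\to\infty$.

Suppose first that their characteristics at radius $1/2$ tend to infinity along a subsequence. Choose $r_n\in(1/2,1)$ outside the exceptional sets of (12). Jensen's formula gives (T1) and (T2) with bounded errors, because $f_n(0)$ stays away from $Z$. Inequality (12) gives (T3), and (T4) is trivial. This contradicts Proposition 9.

So the characteristics at radius $1/2$ are bounded. Then the maps $h_n=\pi\circ f_n$ are equicontinuous near $0$:

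- If $B$ is hyperbolic, this is the Schwarz lemma.
- If $B$ is elliptic, their lifts to $\mathbb C$ have bounded Dirichlet integrals on $|z|<1/4$.
- If $B=\mathbb C^*$, the harmonic functions $\log|h_n|$ are bounded in $L^1$ on $|z|=1/2$, by Jensen's formula.

Since $\pi(x)\in U'$, Lemma 3(1) bounds $f_n'(0)$, a contradiction. ∎

## 5. The remaining case and the corollaries

Let $X$ be any irregular surface of log general type. If $\bar X$ has no nonzero holomorphic $1$-form, the quasi-Albanese variety of $X$ is a torus. Then $X$ dominates $\mathbb C^*$, and §4 applies.

Otherwise there is a nonconstant morphism $\alpha:\bar X\to A$ to a simple abelian variety. If its image is a curve, §4 applies again. So assume that $\alpha$ is generically finite onto its image. This case belongs to the known theory [NWY2, Y]. We deduce the form we need from [NWY].

Let $E$ be the union of the curves contracted by $\alpha$.

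**Lemma 10.** *There is no holomorphic map $f:\mathbb C\to\bar X$ with $g=\alpha\circ f$ nonconstant and $f^{-1}(D)\subset f^{-1}(E)$.*

*Proof.* By the Bloch–Ochiai theorem and the simplicity of $A$, the curve $g$ is Zariski dense. So $\dim A=2$, and $f$ is Zariski dense.

Let $R\sim K_{\bar X}$ be the ramification divisor of $\alpha$. Choose a reduced ample divisor $\Theta$ containing $\alpha(R\cup D)$, and an integer $k$ with $R+D\le k\alpha^*\Theta$. The Main Theorem of [NWY], parts (ii) and (iii), together with the first main theorem, gives
$$m_g(r,\Theta)+N(r,g^*\Theta)-N_1(r,g^*\Theta)+N_1(r,g^*\alpha(E))\le\epsilon T_f(r)$$
for every $\epsilon>0$, outside a set of finite measure. Here $m_g$ is the proximity function, and $\alpha(E)$ is a finite set.

Every point of $f^{-1}(R\cup D)\setminus f^{-1}(E)$ maps to a noncontracted component of $R$. It is therefore a multiple point of $g^*\Theta$. Hence
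$$T_f(r,R+D)\le2k\epsilon\,T_f(r)+O(1).$$
For small $\epsilon$ this contradicts the bigness of $R+D$. ∎

Let $\bar X\to X_0\to A$ be the Stein factorization of $\alpha$. Holomorphic discs in $X$ are locally equicontinuous as maps to $X_0$. Otherwise rescaling would give a nonconstant entire curve in $X_0$. Its lift to $\bar X$ is Zariski dense by Bloch–Ochiai, and meets $D$ only in $E$ by Hurwitz's theorem. This contradicts Lemma 10.

Let $\theta_0$ be the pullback of a Fubini–Study form from $X_0$. Equicontinuity gives
$$f^*\theta_0\le C\kappa_{Y\setminus f^{-1}(D)}$$
whenever $f:Y\to\bar X$ is holomorphic and $Y\setminus f^{-1}(D)$ is hyperbolic. The class of $\theta_0$ is big, so it is the sum of an ample class and an effective $\mathbb Q$-divisor $E'$.

Take $Z\supset D\cup E\cup\operatorname{Supp}E'$. The last inequality gives (c) directly. It gives (b) by (12) and the first main theorem. Assertion (a) follows as before, and (d) follows from Gauss–Bonnet. This completes the proof of Theorem 1. ∎

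*Proof of Corollary 2.* (1) This follows from Theorem 1(a) and Brody's theorem.

(2) The complement is of log general type. If $P_1,P_2$ define two components, of degrees $d_1,d_2$, then $P_1^{d_2}/P_2^{d_1}$ is a nonconstant unit on it. So Theorem 1 applies.

Now let $D=D_1+D_2$ be very general of degree $d\ge5$. Chen's theorem [Ch] states that the normalization $f:Y\to\mathbb P^2$ of any irreducible curve not contained in $D$ satisfies
$$2g(Y)-2+\#f^{-1}(D)\ge(d-4)\deg f(Y)>0.$$
With Theorem 1(a), this excludes all nonconstant entire curves from the complement. Each $D_i\setminus D_j$ has Euler characteristic $-d_i(d-3)<0$. Green's theorem gives the hyperbolic embedding.

(3) By [CDY2, Theorem A], if a smooth quasi-projective variety contains a Zariski dense entire curve, every complex linear representation of its fundamental group has virtually nilpotent image. If the image were infinite, a subgroup of finite index in $\pi_1(X)$ would surject onto $\mathbb Z$. The corresponding finite étale cover is irregular and of log general type, and the entire curve lifts to it. This contradicts Theorem 1(a). ∎
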